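\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[A Weyl law for maximal eigenvalues]
{A Weyl law and sharp growth bounds for maximal Steklov and Laplace eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the maximal eigenvalues of a surface grow. On a
compact surface of Euler genus $h$, with any number of boundary components, we
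prove that $\sqrt{\sigma_kL}\le\sqrt{8\pi k}+C\sqrt h$, where $\sigma_k$ is the
$k$-th Steklov eigenvalue, $L$ is the boundary length and $C$ is an absolute
constant. The same bound holds for Laplace eigenvalues normalized by area. The
constant $8\pi$ is optimal in every topology and in every conformal class. On the
torus we obtain an explicit remainder. In every dimension we show that the
maximal Steklov eigenvalues of domains in a closed manifold obey a Weyl law, in
which the manifold enters only through its volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ be the Steklov eigenvalues of a
compact connected Riemannian surface with boundary of length $L$. The product
$\sigma_kL$ is scale invariant, and one would like to know how large it can be
when only the topology is prescribed. For $k=1$, Fraser and Schoen \cite{FS}
related this question to free boundary minimal surfaces in the ball and answered
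it for the annulus and the M\"obius band. They also began the study of the case
in which the genus is fixed and the number of boundary components is not. That
case turned out to contain the corresponding problem for closed surfaces. For a
closed surface $\Sigma$ let
\[
  \Lambda_k(\Sigma)=\sup_g\lambda_k(g)A(g),
\]
where $\lambda_k$ is the $k$-th nonzero eigenvalue of the Laplacian and $A$ is
the area. By work of Girouard, Karpukhin and Lagac\'e \cite{GL,GKL}, the supremum
of $\sigma_kL$ over all metrics on $\Sigma$ with any number of disks removed is
equal to $\Lambda_k(\Sigma)$. (In particular the genus zero limit for $k=1$ is
$8\pi$, which corrects the value given in \cite{FS}.) The whole sequence
$\Lambda_k(\Sigma)$ is known for the sphere \cite{KNPP1} and for the projective
plane \cite{K2}. To our knowledge, even its leading term as $k\to\infty$ has not
been determined for any other surface.

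In this paper we find the leading term for all surfaces, with a remainder which
is uniform in the topology. The \emph{Euler genus} of a closed surface is
$h=2-\chi$, so $h$ is twice the genus in the orientable case. The Euler genus of
a surface with boundary is that of the closed surface obtained by capping it off
with disks. The following theorem is proved in Section \ref{section:surfaces}.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every compact
connected Riemannian surface of Euler genus $h$ with nonempty boundary, and every
$k\ge1$,
\[
  \sqrt{\sigma_kL}\le\sqrt{8\pi k}+C\sqrt h .
\]
For every closed connected surface $\Sigma$ of Euler genus $h$,
\[
  \sqrt{\Lambda_k(\Sigma)}\le\sqrt{8\pi k}+C\sqrt h .
\]
\end{theorem}

Neither the number of boundary components nor orientability plays a role. Colbois
and El Soufi \cite{CE} showed that $\lambda_kA$ can be made arbitrarily close to
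$8\pi k$ in every conformal class. Hence
\[
  \lim_{k\to\infty}\frac{\Lambda_k(\Sigma)}{k}=8\pi
\]
for every closed surface, and the same limit holds in each conformal class and
for the Steklov suprema. For a fixed metric Weyl's law gives
$\lambda_kA\sim4\pi k$, so optimizing the metric gains exactly a factor of two.
The order of the term $\sqrt h$ cannot be improved, since $\Lambda_1$ grows
linearly with the genus \cite{BBD}.

Theorem \ref{main} also bounds the area of minimal surfaces in any codimension.
Suppose a free boundary minimal surface immersed in a unit ball has exactly $k$
Steklov eigenvalues less than $1$, counting $\sigma_0$. Then $\sigma_k=1$ and
$L=2A$, so $2A\le(\sqrt{8\pi k}+C\sqrt h)^2$. The same holds for a closed minimal
surface in a unit sphere with exactly $k$ Laplace eigenvalues less than $2$.

For the torus we compute the remainder in Section \ref{section:torus}.

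\begin{theorem}\label{torus}
Let $m$ denote either $\lambda_kA$ for a metric on the torus, or $\sigma_kL$ for
a metric on the torus with finitely many disks removed. Then
\[
  m\le 8\pi k+\pi\Big(\frac{2m}{\sqrt3}\Big)^{1/2}.
\]
\end{theorem}

For example $\Lambda_2(T^2)<25.7\pi$ and $\Lambda_3(T^2)<35.4\pi$. The values
conjectured by Kao, Lai and Osting \cite{KLO} are about $22.5\pi$ and $30.5\pi$.

The independence of the leading term from the topology is not special to
dimension two. For a closed connected Riemannian manifold $(M^n,g)$ put
\[
  \sigma_k^*(M,g)=\sup_{\Omega\subset M}\sigma_k(\Omega)\,|\p\Omega|,
\]
the supremum being over smooth domains with nonempty boundary. In Section
\ref{section:weyl} we prove the following.

\begin{theorem}\label{weyl}
For each $n\ge2$ there is a constant $a_n\in(0,\infty)$ such that every closed
connected Riemannian manifold $(M^n,g)$ satisfies
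\[
  \lim_{k\to\infty}k^{-2/n}\sigma_k^*(M,g)=a_n\Vol(M,g)^{(n-2)/n}.
\]
Moreover $a_2=8\pi$.
\end{theorem}

The proofs cut the manifold into pieces which can be placed in a model space: the
sphere, the projective plane or a cube. The point is to lose nothing in the
leading constant, although the mass may be distributed in an arbitrary way. We do
not estimate the error made by a cutoff function against the eigenvalue. We treat
it as a potential of variable sign and carry it to the model space along with the
mass. The sharp inequality on the model remains true for such potentials, so the
cutoff costs only its Dirichlet integral. By averaging over the position of the
cuts we ensure that little mass lies near them.

We now describe the earlier work. The case $k=1$ goes back to Hersch \cite{He} and
to Yang and Yau \cite{YY}. Korevaar \cite{Ko} proved
$\lambda_kA\le C(h+1)k$ for orientable surfaces, and Grigor'yan, Netrusov and Yau
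\cite{GNY} extended his method to Schr\"odinger operators. Hassannezhad \cite{Ha}
separated the two parameters, obtaining bounds of the form $C_1k+C_2h$ for both
$\lambda_kA$ and $\sigma_kL$. Theorem \ref{main} shows that every $C_1>8\pi$ is
admissible in these bounds, while no $C_1<8\pi$ is. Karpukhin, Nadirashvili,
Penskoi and Polterovich \cite{KNPP1} proved $\Lambda_k(S^2)=8\pi k$, and Karpukhin
\cite{K2} treated $\RP^2$. We use both theorems in an essential way. In orientable
genus $\gamma$ the first of them gives
$\Lambda_k\le8\pi k\lfloor(\gamma+3)/2\rfloor$ by means of branched covers
\cite{KNPP2}, and this has the wrong slope as soon as $\gamma\ge1$. When the
number $b$ of boundary components is fixed the situation is different, since then
$\sigma_kL\le2\pi(k+\gamma+b-1)$ by \cite{K1}.

Three ideas used below are borrowed. The reduction of signed potentials to
nonnegative ones is due to Grigor'yan, Nadirashvili and Sire \cite{GNS}; we
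include a proof because we need it with no loss in the constant. The use of the
hyperbolic metric to make the dependence on $h$ additive is as in \cite{Ha}. The
role of the cube in Theorem \ref{weyl} is modelled on the Weyl law for the volume
spectrum of Liokumovich, Marques and Neves \cite{LMN}.

Our results are asymptotically sharp, but they fall short of exact values. We do
not determine $\Lambda_k(\Sigma)$ for any new pair $(\Sigma,k)$. We do not know
whether the remainder $O(\sqrt{hk}+h)$ can be replaced by $O(h)$, as the
conjecture of \cite{KLO} would imply for the torus. We do not compute $a_n$ for
$n\ge3$.

\section{Notation and preliminaries}\label{section:prelim}

All manifolds are connected, and open subsets need not be. Let $(M^n,g)$ be a
closed manifold or a Euclidean cube. For a real function $V\in L^\infty(M)$ we
consider the quadratic form
\[
  Q_V(f)=\int_M\big(|\n f|^2-Vf^2\big)\,dv,\qquad f\in H^1(M).
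\]
Its index $\Ind(V)$ is the largest dimension of a subspace on which it is negative
definite. By the spectral theorem, $\Ind(V)\le k$ if and only if $Q_V\ge0$ on a
subspace of codimension at most $k$. For an open set $U\subset M$ we write
$\Ind(V;U)$ for the index of $Q_V$ on $H^1_0(U)$. If the open sets $U_i$ are
disjoint, then
\begin{equation}\label{additive}
  \sum_i\Ind(V;U_i)\le\Ind(V).
\end{equation}
For $k\ge0$ we define
\[
  \widetilde\Lambda_k(M,g)=\sup\Big\{\int_MV\,dv:\ V\in L^\infty(M),\ \Ind(V)\le k\Big\}.
\]
No sign condition is imposed on $V$. Testing with $f=1$ shows that
$\widetilde\Lambda_0=0$.

Now let $M$ be closed. For a smooth positive function $\beta$, let
$0=\lambda_0(\beta)<\lambda_1(\beta)\le\cdots$ be the eigenvalues of
$-\Delta f=\lambda\beta f$. For $\lambda>0$ we have $\Ind(\lambda\beta)\le k$
exactly when $\lambda\le\lambda_k(\beta)$. Put
\[
  \Lambda_k(M,g)=\sup_\beta\ \lambda_k(\beta)\int_M\beta\,dv .
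\]
Then $\Lambda_k\le\widetilde\Lambda_k$. If $n=2$, then $\Lambda_k(M,g)$ is the
supremum of $\lambda_kA$ over the conformal class of $g$, and $\Lambda_k(M)$ is
the supremum of these numbers over $g$.

We will need three known results. The first is from \cite{KNPP1} and \cite{K2}.

\begin{theorem}\label{models}
For $k\ge1$ we have $\Lambda_k(S^2)=8\pi k$ and $\Lambda_k(\RP^2)=8\pi k+4\pi$.
\end{theorem}

The second is the coarse bound of \cite{GNY}.

\begin{theorem}\label{coarse}
For a closed manifold $(M^n,g)$ there is a constant $C(M,g)$ such that
$\Lambda_k(M,g)\le C(M,g)k^{2/n}$ for all $k\ge1$.
\end{theorem}

The third is the homogenization theorem of \cite{GL}.

\begin{theorem}\label{homog}
Let $\beta$ be a smooth positive function on a closed manifold $(M^n,g)$,
$n\ge2$. There are domains $\Omega_j\subset M$, each the complement of finitely
many disjoint small balls, such that for every $k$
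\[
  \sigma_k(\Omega_j)|\p\Omega_j|\to\lambda_k(\beta)\int_M\beta\,dv .
\]
\end{theorem}

Throughout we fix a smooth even function $\varphi:\R\to[0,1]$ which vanishes on
$[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$.

\section{Potentials which change sign}\label{section:signed}

We first show that nothing is gained by allowing the potential to be negative.
The argument follows \cite{GNS}.

\begin{proposition}\label{signed}
If $M$ is closed, then $\widetilde\Lambda_k(M,g)=\Lambda_k(M,g)$.
\end{proposition}

\begin{proof}
We may assume $k\ge1$. Let $\Ind(V)\le k$, and fix $B>\|V\|_\infty$. The set of
potentials $W$ with $|W|\le B$ and $\Ind(W)\le k$ is weak* compact, because
negativity of $Q_W$ on a given finite dimensional space is a weak* open condition.
Let $W$ maximize $\int_MW$ on this set, so that $\int W\ge\int V$. We claim that
$W\ge0$.

Let $E$ be the kernel of $\Delta+W$. It is finite dimensional, and its elements
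belong to $W^{2,p}$ for all finite $p$. Let $\mathcal H$ be the convex set of
bounded functions $\eta$ with $|W+\eta|\le B$. For $\eta\in\mathcal H$ define a
quadratic form on $E$ by $q_\eta(u)=-\int\eta u^2$.

There is no $\eta\in\mathcal H$ for which $\int\eta>0$ and $q_\eta$ is positive
definite. Indeed, suppose there were. Let $u\in E$, and let $\psi$ lie in the
positive spectral subspace of $-\Delta-W$. Then, with $L^2$ norms and constants
$c,C>0$,
\[
  Q_{W+s\eta}(u+\psi)\ge c\|\psi\|^2+cs\|u\|^2-Cs\|u\|\|\psi\|-Cs\|\psi\|^2 .
\]
For small $s>0$ the right side is nonnegative. The functions $u+\psi$ form a
subspace of codimension $\Ind(W)\le k$, so $\Ind(W+s\eta)\le k$. This contradicts
the choice of $W$.

We may therefore separate the convex set
$\{(\int\eta,q_\eta):\eta\in\mathcal H\}$ from the open convex cone of pairs
$(s,q)$ with $s>0$ and $q$ positive definite. This gives $t\ge0$ and
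$u_1,\dots,u_l\in E$ such that $t$ and $w=\sum u_i^2$ are not both zero, and
\[
  \int_M\eta\,(t-w)\,dv\le0\qquad\text{for all }\eta\in\mathcal H .
\]
It follows that $W=B$ almost everywhere on $\{w<t\}$, and $W=-B$ almost everywhere
on $\{w>t\}$. We also have
\begin{equation}\label{bochner}
  \Delta w=2\sum_i|\n u_i|^2-2Ww .
\end{equation}
On the open set $\{w>t\}$ this gives $\Delta w\ge2Bw>0$, so $w$ cannot attain its
maximum there. Thus $w\le t$ everywhere, and in particular $t>0$. Since
$w\in W^{2,2}$, we have $\Delta w=0$ almost everywhere on $\{w=t\}$. There
\eqref{bochner} gives $W=t^{-1}\sum|\n u_i|^2\ge0$. On the rest of $M$ we have
$W=B$, and the claim follows.

It remains to show that $\int W\le\Lambda_k(M,g)$, and we may assume
$W\not\equiv0$. Let $Y$ be a subspace of codimension at most $k$ on which
$Q_W\ge0$. Since $W\ge0$ and $W\not\equiv0$, for $f\in Y$ we have
\[
  \|f\|_{H^1}^2\le C\int\big(|\n f|^2+Wf^2\big)\le2C\int|\n f|^2 .
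\]
Choose smooth positive functions $\beta_j\to W$ in $L^n$. By the H\"older and
Sobolev inequalities, $\int\beta_jf^2\le(1+o(1))\int|\n f|^2$ uniformly for
$f\in Y$. Hence $\lambda_k(\beta_j)\ge1-o(1)$, and so
$\int W=\lim\int\beta_j\le\Lambda_k(M,g)$.
\end{proof}

From now on we write $\Lambda_k$ for $\widetilde\Lambda_k$, on cubes as well as on
closed manifolds. The next statement reduces the Steklov problem to the study of
$\Lambda_k$. For surfaces it is contained in \cite{GKL}.

\begin{proposition}\label{steklov}
If $M$ is closed, then $\sigma_k^*(M,g)=\Lambda_k(M,g)$.
\end{proposition}

\begin{proof}
Theorem \ref{homog} gives $\sigma_k^*\ge\Lambda_k$. Conversely, let $\Omega$ be a
smooth domain and $\sigma=\sigma_k(\Omega)$. Let $Y$ consist of those
$f\in H^1(M)$ whose trace on $\p\Omega$ is orthogonal to the eigenfunctions for
$\sigma_0,\dots,\sigma_{k-1}$. For $f\in Y$,
\[
  \sigma\int_{\p\Omega}f^2\le\int_\Omega|\n f|^2,\qquad
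  \|f\|^2_{H^1(\Omega)}\le C\int_\Omega|\n f|^2 .
\]
Let $\Omega_\delta\subset\Omega$ be the collar of width $\delta$ along $\p\Omega$.
Applying the trace inequality on the parallel hypersurfaces gives
$\int_{\Omega_\delta}f^2\le C\delta\|f\|^2_{H^1(\Omega)}$. Integrating along
normal geodesics, we then obtain
\[
  \Big|\frac1\delta\int_{\Omega_\delta}f^2-\int_{\p\Omega}f^2\Big|
  \le C\int_{\Omega_\delta}\big(|f||\n f|+f^2\big)
  \le C\delta^{1/2}\|f\|^2_{H^1(\Omega)} .
\]
Thus, for a suitable constant $C$, the potential
$V_\delta=(1+C\delta^{1/2})^{-1}\sigma\delta^{-1}\mathbf 1_{\Omega_\delta}$
satisfies $Q_{V_\delta}\ge0$ on $Y$. Therefore
$\int V_\delta\le\Lambda_k(M,g)$, and we let $\delta\to0$.
\end{proof}

We can now transplant a piece of a manifold into a model space.

\begin{lemma}\label{transplant}
Let $V\in L^\infty(M)$, let $U\subset M$ be open, and let $\chi\in C_c^\infty(U)$
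with $0\le\chi\le1$. Suppose that $U$ is smoothly embedded in a closed manifold or
cube $(P,g_P)$ of the same dimension, in such a way that
\[
  |\n f|^2_g\,dv_g\le\theta\,|\n f|^2_{g_P}\,dv_{g_P}\quad\text{on }U
\]
for all $f$ and some constant $\theta>0$. If $l=\Ind(V;U)$, then
\[
  \int_U\big(V\chi^2-|\n\chi|^2\big)\,dv_g\le\theta\,\Lambda_l(P,g_P).
\]
\end{lemma}

\begin{proof}
Define $W$ on $P$ by
\[
  \theta\,W\,dv_{g_P}=(V\chi^2+\chi\Delta_g\chi)\,dv_g
\]
on $U$, and by $W=0$ elsewhere. It is bounded, since $\chi$ has compact support.
For $f\in H^1(P)$, integration by parts and the bound $\chi\le1$ give
\[
  Q_V(\chi f)=\int_U\chi^2|\n f|_g^2\,dv_g-\int_U(V\chi^2+\chi\Delta_g\chi)f^2\,dv_g
  \le\theta\,Q_W(f).
\]
Hence multiplication by $\chi$ is injective on any space on which $Q_W$ is
negative definite, and maps it to a subspace of $H^1_0(U)$ on which $Q_V$ is
negative definite. Thus $\Ind(W)\le l$, and $\int_PW\le\Lambda_l(P,g_P)$. Finally
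$\int\chi\Delta_g\chi=-\int|\n\chi|^2$.
\end{proof}

For a conformal embedding of surfaces we may take $\theta=1$. Note that $W$ has no
sign even when $V$ is positive. This is why Proposition \ref{signed} is needed.

\section{The eigenvalue bound on surfaces}\label{section:surfaces}

In this section $C$ denotes an absolute constant, which may change from line to
line. We first construct the cutoff functions.

\begin{proposition}\label{cutoff}
There is an absolute constant $\delta_0>0$ with the following property. Let
$\Sigma$ be a closed Riemannian surface of Euler genus $h\ge2$, let $\mu$ be a
finite positive measure on $\Sigma$, and let $0<\delta\le\delta_0$. Then there are
finitely many disjoint open sets $U_i$, and functions
$\chi_i\in C^\infty_c(U_i)$ with values in $[0,1]$, such that:
\begin{enumerate}
\item each $U_i$ embeds conformally in $S^2$, except for at most $h$ of them,
which embed conformally in $\RP^2$;
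\item the function $\chi=\sum\chi_i$ satisfies
\[
  \int_\Sigma|\n\chi|^2\,dv\le\frac{Ch}{\delta},\qquad
  \int_\Sigma(1-\chi^2)\,d\mu\le C\delta\,\mu(\Sigma).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The statement is conformally invariant, so we may assume that the metric has
curvature $-1$ or $0$. We will use that, in Mercator coordinates, any flat
cylinder $(-T,T)\times S^1$ embeds conformally in $S^2$, and its quotient by
$(t,\vartheta)\mapsto(-t,\vartheta+\pi)$ embeds conformally in $\RP^2$.

\medskip
\noindent{\em Case 1: $h\ge3$.} The metric is hyperbolic and has area
$2\pi(h-2)$. By the Margulis lemma there is an absolute constant $r\in(0,1)$ such
that each component of the thin part $\{\operatorname{inj}<4r\}$ is an embedded
tube about a simple closed geodesic. Such a tube is conformally a flat cylinder
or a flat M\"obius band. At most $h$ tubes are M\"obius bands, because they are
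disjoint.

Let $p_1,\dots,p_J$ be a maximal $r$-separated subset of the thick part
$\{\operatorname{inj}\ge4r\}$. The balls $B_r(p_j)$ cover the thick part, and the
balls $B_{4r}(p_j)$ are embedded disks. Since the balls $B_{r/2}(p_j)$ are
disjoint, comparison of areas shows that $J\le Ch$, and that no point lies in more
than $C$ of the balls $B_{4r}(p_j)$.

Assume $\delta\le r/2$, and put $d_j=\dist(\cdot,p_j)$. For any $x$, the set of
$t\in[2r,3r]$ with $|d_j(x)-t|<\delta$ has length at most $2\delta$, and it is
empty unless $x\in B_{4r}(p_j)$. By Fubini's theorem there is $t_j\in[2r,3r]$ for
which the annulus $A_j=\{|d_j-t_j|<\delta\}$ satisfies
\[
  \mu(A_j)\le\frac{2\delta}{r}\,\mu(B_{4r}(p_j)).
\]
Define the smooth function
\[
  \chi=\prod_{j=1}^J\varphi\Big(\frac{d_j-t_j}{\delta}\Big).
\]
It equals $1$ outside $\bigcup A_j$. The annuli $A_j$ have bounded overlap, and
each has area at most $C\delta$. Therefore
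$\int|\n\chi|^2\le CJ/\delta$ and
$\int(1-\chi^2)\,d\mu\le\sum\mu(A_j)\le C\delta\mu(\Sigma)$. This proves (2).

The function $\chi$ vanishes near the circles $S_j=\p B_{t_j}(p_j)$. Consider the
components of $\Sigma\setminus\bigcup S_j$ which meet the support of $\chi$. There
are finitely many, by compactness. A component which lies in one of the disks
$B_{t_j}(p_j)$ embeds conformally in $S^2$, and we take it as one of the $U_i$.
Any other component misses all these disks, so it misses the thick part and lies
in a tube. For each tube we take the union of the components of this second kind
which it contains as a single $U_i$. With $\chi_i=\chi\mathbf 1_{U_i}$ we obtain
(1).

\medskip
\noindent{\em Case 2: the torus.} Write $\Sigma=\R^2/\Gamma$, let $v$ be a
shortest nonzero vector of $\Gamma$, and let $A$ be the area. Then
\[
  K=\frac{|v|^2}{A}\le\frac2{\sqrt3}.
\]
There is a linear map $x:\Sigma\to\R/\Z$ whose fibers are the closed geodesics in
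the direction $v$, and $|\n x|=|v|/A$. Thus for any function $\zeta$ on $\R/\Z$,
\begin{equation}\label{torusenergy}
  \int_\Sigma|\n(\zeta\circ x)|^2\,dv=K\int_0^1(\zeta')^2 .
\end{equation}
For $\delta\le1/16$ take $\chi=\varphi(\dist(x,t)/\delta)$, with $t\in\R/\Z$
chosen so that $\mu(\{\dist(x,t)<\delta\})\le2\delta\mu(\Sigma)$. The single open
set $\{x\ne t\}$ is a flat cylinder.

\medskip
\noindent{\em Case 3: the Klein bottle.} Here $\Sigma$ is the quotient of $\R^2$
by the maps $(x,y)\mapsto(x+a,-y)$ and $(x,y)\mapsto(x,y+b)$. If $b\le a$, we
argue as in Case 2 with the map $x/a:\Sigma\to\R/\Z$, for which $K=b/a\le1$. If
$b>a$, we use the function $s=b^{-1}\dist(y,b\Z)\in[0,\frac12]$. Take
$\chi=\varphi((s-t)/\delta)$, with $t\in[\frac18,\frac38]$ chosen so that
$\mu(\{|s-t|<\delta\})\le8\delta\mu(\Sigma)$. Its Dirichlet integral is at most
$Ca/(b\delta)\le C/\delta$, and the sets $\{s<t\}$ and $\{s>t\}$ are flat M\"obius
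bands.
\end{proof}

We are now able to prove the main estimate.

\begin{proof}[Proof of Theorem \ref{main}]
A compact Riemannian surface with boundary is isometric to a domain in a closed
surface of the same Euler genus. By Proposition \ref{steklov} it is therefore
enough to bound $\Lambda_k(\Sigma,g)$ for closed $\Sigma$. For $h=0,1$ the bound
follows from Theorem \ref{models}, so assume $h\ge2$.

Let $\beta$ be smooth and positive. Put $V=\lambda_k(\beta)\beta$ and
$m=\int V\,dv$, so that $\Ind(V)\le k$. Apply Proposition \ref{cutoff} to the
measure $\mu=V\,dv$, and let $k_i=\Ind(V;U_i)$. By Lemma \ref{transplant},
Proposition \ref{signed} and Theorem \ref{models},
\[
  \int_{U_i}\big(V\chi_i^2-|\n\chi_i|^2\big)\,dv\le8\pi k_i+c_i,
\]
where $c_i=0$ for the sets which embed in $S^2$ and $c_i=4\pi$ for the others.
This includes the case $k_i=0$, since $\Lambda_0=0$. We have $\sum k_i\le k$ by
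\eqref{additive}. Summing over $i$ gives
\[
  m\le8\pi k+4\pi h+\frac{Ch}{\delta}+C\delta m .
\]
With $\delta=\min\{\delta_0,\sqrt{h/m}\}$ this becomes
$m\le8\pi k+C\sqrt{hm}+Ch$. Completing the square, we obtain
$\sqrt m\le\sqrt{8\pi k}+C\sqrt h$.
\end{proof}

\begin{remark}
By Proposition \ref{signed}, the theorem also counts negative eigenvalues of
Schr\"odinger operators. If $V$ is any bounded potential on a closed surface and
$m=\int V\,dv\ge0$, then
\[
  \Ind(V)\ge\frac1{8\pi}\big(\sqrt m-C\sqrt h\big)_+^2 .
\]
This is the inequality of \cite{GNY,GNS} in dimension two, with the optimal
leading constant. Taking $V$ to be a multiple of the characteristic function of a
domain shows that the bound of Theorem \ref{main} holds for normalized Neumann
eigenvalues as well.
\end{remark}

\section{The torus}\label{section:torus}

On the torus a single cut suffices, and we can choose the best profile for the
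cutoff. Theorem \ref{torus} follows from the next result, together with
Proposition \ref{steklov} and the inequality $K\le2/\sqrt3$.

\begin{proposition}
Let $g$ be a flat metric on the torus, with shortest closed geodesic of length
$|v|$ and area $A$, and let $K=|v|^2/A$. Then $\Lambda=\Lambda_k(T^2,g)$ satisfies
\[
  \Lambda\le8\pi k+\pi\sqrt{K\Lambda}.
\]
\end{proposition}

\begin{proof}
Let $V=\lambda_k(\beta)\beta$ and $m=\int V\,dv$. It is enough to prove
$m\le8\pi k+\pi\sqrt{Km}$. This is clear if $m\le\pi^2K$. Otherwise
$w=\pi\sqrt{K/m}$ is less than $1$, and we define $\zeta$ on
$\R/\Z=[-\frac12,\frac12]$ by
\[
  \zeta(s)=\sin\frac{\pi|s|}{w}\quad\text{for }|s|\le\frac w2,\qquad
  \zeta(s)=1\quad\text{otherwise.}
\]
Then $\int(\zeta')^2=\pi^2/(2w)$ and $\int(1-\zeta^2)=w/2$. Let $x$ be the map in
\eqref{torusenergy}. By averaging, there is $t$ such that $\chi=\zeta(x-t)$
satisfies $\int V(1-\chi^2)\le mw/2$.

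The function $\chi$ is an $H^1$ limit of smooth functions with values in $[0,1]$
and with compact support in the cylinder $\{x\ne t\}$. Hence Lemma
\ref{transplant}, with $P=S^2$, gives $\int(V\chi^2-|\n\chi|^2)\le8\pi k$. By
\eqref{torusenergy},
\[
  m\le8\pi k+\frac{mw}{2}+\frac{\pi^2K}{2w}=8\pi k+\pi\sqrt{Km}.\qedhere
\]
\end{proof}

Solving the quadratic inequality, we find
\[
  \sqrt{\Lambda_k(T^2)}\le a+\sqrt{a^2+8\pi k},\qquad a^2=\frac{\pi^2}{2\sqrt3}.
\]
This gives the numerical values in the introduction.

\section{The Weyl law in all dimensions}\label{section:weyl}

We begin by defining the constant $a_n$. Let $I=[0,1]^n$. By scaling, a cube of
side $s$ satisfies $\Lambda_k(sI)=s^{n-2}\Lambda_k(I)$.

\begin{lemma}\label{cube}
The number $a_n=\sup_{k\ge1}k^{-2/n}\Lambda_k(I)$ is finite and positive, and it
equals $\lim_{k\to\infty}k^{-2/n}\Lambda_k(I)$. In particular, for every cube $P$
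and every $k\ge0$,
\begin{equation}\label{cubebound}
  \Lambda_k(P)\le a_nk^{2/n}|P|^{1-2/n}.
\end{equation}
\end{lemma}

\begin{proof}
The constant potential $\pi^2$ has index $1$ on $I$, so $a_n>0$. Suppose
$\Ind(V)\le k$ on $I$, and extend $V$ by even reflections to the torus
$(\R/2\Z)^n$. The space $H^1$ of the torus splits into $2^n$ parity classes. They
are orthogonal for the extended form, and each restricts injectively to $H^1(I)$.
The extended potential therefore has index at most $2^nk$. Proposition
\ref{signed} and Theorem \ref{coarse} now show that $a_n<\infty$.

Next let $\Ind(V)\le l$ on $I$. Divide $I$ into $q^n$ cubes of side $1/q$, and
place on each of them a translate of $q^2V(q\,\cdot)$. The resulting form is
nonnegative once $l$ linear conditions are imposed on each small cube, and the new
potential has integral $q^2\int V$. Thus $\Lambda_{q^nl}(I)\ge q^2\Lambda_l(I)$.
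Since $\Lambda_k(I)$ is nondecreasing in $k$, it follows that
$\liminf_kk^{-2/n}\Lambda_k(I)\ge l^{-2/n}\Lambda_l(I)$ for every $l\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
By Proposition \ref{steklov} we may replace $\sigma_k^*(M,g)$ by
$\Lambda_k(M,g)$. Fix a small $\e>0$ and put $\theta=1+\e$. Choose $r>0$ so small
that every ball of radius $4r$ lies in a normal coordinate chart in which both the
volume element and the Dirichlet integrand of $g$ agree with the Euclidean ones up
to a factor $\theta$. Choose points $p_1,\dots,p_J$ such that the balls $B_r(p_j)$
cover $M$. For $t=(t_1,\dots,t_J)\in[2r,3r]^J$ let
\[
  \Omega_j=B_{t_j}(p_j)\setminus\bigcup_{i<j}\overline{B_{t_i}(p_i)} .
\]
These open sets are disjoint, and they cover the complement of the spheres
$\p B_{t_j}(p_j)$. We regard $\Omega_j$ as a subset of $\R^n$ by normal
coordinates at $p_j$.

The boundary of $\Omega_j$ lies in the union of the spheres. So for small $s$ its
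$s$-neighborhood has volume at most $C_\e s$, uniformly in $t$. We can therefore
fix $s>0$ such that the following holds for every $t$ and every translate of the
cubical grid of side $s$. Summed over $j$, the grid cubes which meet $\Omega_j$
have Euclidean volume at most $\theta^2\Vol(M)$, and the grid cubes which are
contained in $\Omega_j$ have Euclidean volume at least $\theta^{-2}\Vol(M)$.

\medskip
\noindent{\em Step 1. The lower bound.} Fix $t$ and a grid. Let $P_1,\dots,P_N$ be
the grid cubes contained in the sets $\Omega_j$, so that
$Ns^n\ge\theta^{-2}\Vol(M)$. Given $k$, put $l=\lfloor k/N\rfloor$, and let $W$ be
a potential of index at most $l$ on a Euclidean cube of side $s$. Define $V$ by
$V\,dv=\theta^{-1}W\,dx$ on each $P_i$, and by $V=0$ elsewhere. Then
\[
  Q_V(f)\ge\theta^{-1}\sum_{i=1}^N\int_{P_i}\big(|\n f|^2-Wf^2\big)\,dx,
\]
where the gradient on the right is Euclidean. Hence $\Ind(V)\le Nl\le k$. Taking
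the supremum over $W$ gives
$\Lambda_k(M,g)\ge\theta^{-1}Ns^{n-2}\Lambda_l(I)$. By Lemma \ref{cube},
\[
  \liminf_{k\to\infty}k^{-2/n}\Lambda_k(M,g)
  \ge\theta^{-1}a_n(Ns^n)^{1-2/n}\ge\theta^{-3}a_n\Vol(M)^{1-2/n}.
\]

\medskip
\noindent{\em Step 2. The upper bound.} Let $V=\lambda_k(\beta)\beta$ and
$m=\int V\,dv$, and let $0<\delta<\frac18\min\{r,s\}$. For $t\in[2r,3r]^J$ and
$y\in[0,s]^n$ define $\chi$ on $\Omega_j$ by
\[
  \chi=\prod_{i=1}^J\varphi\Big(\frac{\dist(\cdot,p_i)-t_i}{\delta}\Big)
  \prod_{\alpha=1}^n\varphi\Big(\frac{\dist(x_\alpha-y_\alpha,s\Z)}{\delta}\Big),
\]
where $x_1,\dots,x_n$ are the coordinates on $\Omega_j$. Put $\chi=0$ elsewhere.
This function is smooth, and $\int|\n\chi|^2\le C_{\e,\delta}$, where the constant
does not depend on $V$, $k$, $t$ or $y$. If $(t,y)$ is chosen uniformly at random,
then at any given point of $M$ the probability that $\chi\ne1$ is at most
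$2J\delta/r+2n\delta/s=C_\e\delta$. We may thus fix $(t,y)$ so that
\[
  \int_MV(1-\chi^2)\,dv\le C_\e\delta m .
\]

For each $j$, and each open cube $P$ of the grid with vertices $y+s\Z^n$ which
meets $\Omega_j$, let $U=\Omega_j\cap P$. These sets are disjoint, the function
$\chi\mathbf 1_U$ belongs to $C_c^\infty(U)$, and $\chi$ is the sum of these
functions. Let $k_U=\Ind(V;U)$. By Lemma \ref{transplant} and \eqref{cubebound},
\[
  \int_U\big(V\chi^2-|\n\chi|^2\big)\,dv\le\theta a_nk_U^{2/n}|P|^{1-2/n}.
\]
We sum over $U$, using H\"older's inequality together with $\sum k_U\le k$ and
$\sum|P|\le\theta^2\Vol(M)$. This gives
\[
  (1-C_\e\delta)\,m\le\theta^3a_nk^{2/n}\Vol(M)^{1-2/n}+C_{\e,\delta}.
\]
Take the supremum over $\beta$, divide by $k^{2/n}$, and let $k\to\infty$ and then
$\delta\to0$. We obtain
\[
  \limsup_{k\to\infty}k^{-2/n}\Lambda_k(M,g)\le\theta^3a_n\Vol(M)^{1-2/n}.
\]

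Since $\e$ was arbitrary, the two steps prove the Weyl law. Applying it to $S^2$
and using Theorem \ref{models}, we conclude that $a_2=8\pi$.
\end{proof}

\end{document}
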